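\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{construction}[equation]{Construction}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
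\newcommand{\cX}{\mathcal{X}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\hofib}{\mathrm{hofib}}
\newcommand{\hocolim}{\operatorname{hocolim}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\comma}{\!\downarrow\!}

\title[Odd-dimensional rational homology cobordisms]{A Madsen--Weiss theorem with finite coefficients for odd-dimensional rational homology cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n\geq 5$, we determine the homology with finite coefficients, in all degrees, of the category of simply connected rational homology $2n$-spheres and their rational homology cobordisms. It is the homology of the fibre of a map from the Madsen--Tillmann space of dimension $2n+1$ to the completed hermitian $Q$-construction of $\bQ$. As a consequence, this category carries Miller--Morita--Mumford classes which have infinite order but vanish rationally.

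The proof is by parametrised surgery along solenoids. Embedding calculus shows that the path components of the space of embeddings of an infinitely cabled handle are acyclic with finite coefficients.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Context: Madsen--Weiss theorems in odd dimensions}

Let $\theta:B\to BO(d)$ be a tangential structure. The cobordism category of $d$-dimensional $\theta$-manifolds has classifying space $\Omega^{\infty-1}\MT\theta$ \cite{GMTW}. When $d=2n\geq 6$ and $B$ is $n$-connected, Galatius and Randal-Williams \cite{GRW} cut this category down by parametrised surgery until its objects are spheres, and so compute the stable homology of diffeomorphism groups.

When $d=2n+1$, the last surgery is obstructed by the intersection forms of the objects, and Ebert's vanishing theorem \cite{Ebert} shows that the obstruction is real. Hebestreit and Perlmutter \cite{HP} remove it by adding Lagrangians to the objects. They leave the homotopy type of the resulting category open and suggest that it involves hermitian $K$-theory. Ebert and Reinhold \cite{ER} use surgery and pseudoisotopy theory to compute the stable rational cohomology of the diffeomorphism groups of $\#^g(S^n\times S^{n+1})$ through degree $n-3$. They offer this as evidence towards an odd-dimensional theory.

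The most direct guess for such a theory is a version of the Kervaire--Milnor sequence for families, that is, a fibre sequence
\[
\{\text{manifolds without homology}\}\longrightarrow\Omega^{\infty-1}\MT\theta\longrightarrow\{\text{hermitian $K$-theory}\}.
\]
If ``without homology'' is meant integrally, the left-hand term is the $h$-cobordism category, which deloops the moduli space of homotopy discs \cite{RS}. Descriptions by $K$- and $L$-theory are then available in the concordance stable range \cite{WW}, but beyond it there are further classes, such as those of Watanabe \cite{Watanabe}. We prove that the guess is correct \emph{in all degrees} if ``without homology'' is meant rationally and the sequence is read with finite coefficients.

\subsection{Main result}

Throughout, $n\geq 5$ and $d=2n+1$. Let $\cH_\theta$ be the following topological category. An object is a compact, simply connected, rationally acyclic $2n$-dimensional $\theta$-manifold with boundary $S^{2n-1}$, in other words a rational homology sphere with a disc removed. A morphism is a simply connected, rationally acyclic $\theta$-cobordism which is a product on the boundary. The morphism spaces are disjoint unions of the moduli spaces $B\Diff^\theta_\partial(M)$ of such cobordisms. The Pontrjagin--Thom construction gives a map
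\[
\alpha:B\cH_\theta\to\Omega^{\infty-1}\MT\theta.
\]

Let $\cW$ be the hermitian $Q$-construction of $\bQ$. Its objects are the nondegenerate $(-1)^n$-symmetric forms on finite-dimensional $\bQ$-vector spaces. A morphism $H\to H'$ is a totally isotropic subspace $U\subset H'$ together with an isometry $U^\perp/U\cong H$. Orthogonal sum makes $B\cW$ an infinite loop space, whose group of components is the Witt group. By \cite{Schlichting}, $\Omega B\cW$ is Karoubi's $U$-theory, the homotopy fibre of the hyperbolic map $K(\bQ)\to GW^{(-1)^n}(\bQ)$. We write $B\cW^\wedge$ for the space obtained by replacing each component with the product of its $p$-completions.

\begin{MainThm}\label{main:A}
Suppose that $B$ is $2$-connected and that $\pi_i(B)\otimes\bQ=0$ for $i\leq n$. The intersection form induces a map $\sigma:\Omega^{\infty-1}\MT\theta\to B\cW^\wedge$, and $\alpha$ lifts to a map
\[
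B\cH_\theta\longrightarrow\hofib(\sigma)
\]
which induces an isomorphism on $H_k(-;\bZ/m)$ for all $k\geq 0$ and all $m\geq 1$.
\end{MainThm}

The map $\sigma$ is constructed in \S\ref{subsec:completion}. On the moduli space of a rationally $(n-1)$-connected $2n$-manifold $W$, it is given by the action of diffeomorphisms on $H_n(W;\bQ)$.

Theorem \ref{main:A} comes from a statement which involves no completion. Let $\cD_\theta$ be defined like $\cH_\theta$, except that objects need only be rationally $(n-1)$-connected, and that for a morphism $M:W\to W'$ we only ask that $H_*(M,W;\bQ)$ be concentrated in degree $n$. The intersection form is a functor $f:\cD_\theta\to\cW$. Its fibre $\cD_{\theta,H}$ over a form $H$ consists of the objects with an isometry $H_n(W;\bQ)\cong H$ and the rational homology cobordisms respecting these isometries. In particular $\cD_{\theta,0}=\cH_\theta$.

\begin{MainThm}\label{main:B}
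Suppose that $B$ is $2$-connected and that $\pi_i(B)\otimes\bQ=0$ for $i\leq n+2$.
\begin{enumerate}
\item Every homotopy fibre of $B\cD_\theta\to\Omega^{\infty-1}\MT\theta$ has the $\bZ/m$-homology of a point, for all $m\geq 1$.
\item For every form $H$, the map $B\cD_{\theta,H}\to\hofib_H(B\cD_\theta\to B\cW)$ induces an isomorphism on $\bZ/m$-homology, for all $m\geq 1$.
\end{enumerate}
\end{MainThm}

Finite coefficients are essential. A class $c\in H^{2n+k}(B;\bZ)$ gives a Miller--Morita--Mumford class $\kappa_c\in H^k(\Omega^{\infty-1}\MT\theta;\bZ)$.

\begin{MainThm}\label{main:C}
Let $B$ be the $(n+2)$-connected cover of $BO(2n+1)$ and let $k>0$. Suppose that the image of $c\in H^{2n+k}(B;\bZ)$ in rational cohomology is decomposable, and is not a multiple of a component of the Hirzebruch $L$-class. Then $\alpha^*\kappa_c\in H^k(B\cH_\theta;\bZ)$ has infinite order, but is zero in $H^k(B\cH_\theta;\bQ)$.
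\end{MainThm}

This resembles the behaviour of Pontrjagin classes of foliations found by Bott and Heitsch \cite{BH}.

\begin{rem}
\begin{enumerate}
\item Theorem \ref{main:A} applies to framings and to the $n$-connected cover of $BO(2n+1)$, which is the structure used in \cite{HP,ER}. It also covers spin manifolds. Indeed, by Lemma \ref{lem:change} we may replace $B\mathrm{Spin}(d)$ with the fibre of its rational Pontrjagin classes of degree $\leq n$ without changing $\cH_\theta$.
\item The components of $\hofib(\sigma)$ are nilpotent, so Theorem \ref{main:A} determines the $p$-completion of each component of $B\cH_\theta$. With coefficients in $\bZ/p^r$ and for $k\geq 4$, there is an exact sequence
\[
\pi_k(\MT\theta)\to U_k(\bQ)\to\pi_k((B\cH_\theta)^\wedge_p)\to\pi_{k-1}(\MT\theta)\to U_{k-1}(\bQ).
\]
\item These are theorems about a cobordism category. The endomorphisms of the disc in $\cH_\theta$ form the moduli space of simply connected rational homology $(2n+1)$-spheres with a disc removed. We do not compute the group completion of that monoid, or the rational homology of $B\cH_\theta$, and we do not extend the range in \cite{ER}.
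\end{enumerate}
\end{rem}

\subsection{Relation to earlier work}

The groups of rational homology spheres up to rational homology cobordism were studied by Barge, Lannes, Latour and Vogel \cite{BLLV}, and a block theory of homology cobordisms by Anderson \cite{Anderson}. We know of no earlier computation for genuine families of rational homology cobordisms.

The order of our surgeries follows \cite{GRW}. Algebraic cobordism categories, and surgery in them, are developed in \cite{CDH,HS}. The categories $\cD_\theta$ and $\cW$ play parallel roles, although we do not use those results. Proposition \ref{prop:theoremB} is a homological relative of Steimle's additivity theorem \cite{Steimle}. The odd-dimensional theorems of Botvinnik--Perlmutter \cite{BP} and Lobo Fernandes \cite{LF} concern manifolds with a free boundary, where hermitian $K$-theory does not occur. Our solenoids are a geometric form of Sullivan's localisation by telescopes \cite{Sullivan}. The action of cabling maps on embedding spaces was used by Turchin \cite{Turchin} to construct Hodge decompositions.

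\subsection{Method of proof and outline of the paper}

Parametrised surgery needs a contractible space of surgery data. This is usually arranged by allowing redundant handles. In the middle dimension, these create rational homology, which we cannot afford.

We use a minimal set of handles, and replace them by their cables over and over again. The complement of a cable is a rational homology cobordism, so this does no harm in our categories. On the other hand, cabling makes the homotopy groups of the space of embeddings rational, and hence invisible with finite coefficients. All that survives is a homotopy class of maps and, for $n$-handles, a matrix of linking numbers. This is proved in \S\ref{sec:solenoids}, after the preliminaries in \S\ref{sec:prelim}.

In \S\ref{sec:surgery}, we deduce Theorem \ref{main:B}(1) from a version of Quillen's Theorem A. In \S\ref{sec:fibration}, we match the linking numbers with isometries of the intersection form, and deduce Theorem \ref{main:B}(2) from a version of Theorem B. Theorems \ref{main:A} and \ref{main:C} are proved in \S\ref{sec:endgame}.

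\subsubsection*{Notations}

Homology has rational coefficients unless others are displayed. Topological categories are regarded as $\infty$-categories, and fibres and comma categories are formed in that sense. For a functor $F$ with values in sets, $\hocolim F$ is the classifying space of its category of elements. We drop $\theta$ from the notation when it is fixed. We often use the rational Hurewicz theorem: if $N$ is simply connected and rationally $(k-1)$-connected, then $\pi_i(N)\otimes\bQ\cong H_i(N)$ for $0<i\leq 2k-2$.

\section{Categorical and geometric preliminaries}\label{sec:prelim}

\subsection{Acyclicity with finite coefficients}

\begin{defn}
A space is \emph{$\bF$-acyclic} if it has the $\bF_p$-homology of a point for every prime $p$. A map is an \emph{$\bF$-equivalence} if all its homotopy fibres are $\bF$-acyclic.
\end{defn}

By the Serre spectral sequence, a map is an $\bF$-equivalence if and only if it induces an isomorphism on homology for every local system of $\bF_p$-vector spaces on its target and every $p$. (For the converse, pass to universal covers.) So $\bF$-equivalences are closed under composition, base change and homotopy colimits. A connected space whose homotopy groups are all $\bQ$-vector spaces is $\bF$-acyclic, by induction over its Postnikov tower.

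\begin{lem}\label{lem:theoremA}
Let $f:\cX\to\cA$ be a functor. If $B(f\comma H)$ is $\bF$-acyclic for all $H\in\cA$, or if $B(H\comma f)$ is $\bF$-acyclic for all $H\in\cA$, then $Bf$ is an $\bF$-equivalence.
\end{lem}

\begin{proof}
The map $Bf$ is equivalent to $\hocolim_H B(f\comma H)\to\hocolim_H *$. The second case is dual.
\end{proof}

\begin{lem}\label{lem:quotient}
Let $F$ be a functor with values in sets, with a natural action of a $\bQ$-vector space $G$ whose stabilisers are linear subspaces. If $\hocolim F$ is $\bF$-acyclic, then so is $\hocolim F/G$.
\end{lem}

\begin{proof}
The space $\hocolim(F_{hG})=(\hocolim F)_{hG}$ fibres over $BG$ with $\bF$-acyclic fibre, so it is $\bF$-acyclic. The map $F_{hG}\to F/G$ is objectwise an $\bF$-equivalence, because its fibres are the classifying spaces of the stabilisers.
\end{proof}

Now let $f:\cX\to\cA$ be a functor to an ordinary category, with fibres $\cX_H$. Given $a:H\to H'$, $W\in\cX_H$ and $W'\in\cX_{H'}$, let $\cX(W,W')_a$ be the space of morphisms over $a$. Put
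\[
L(W,a):=\hocolim_{W'\in\cX_{H'}}\cX(W,W')_a,\qquad
R(a,W'):=\hocolim_{W\in\cX_H^{\op}}\cX(W,W')_a.
\]
These are the classifying spaces of the categories of lifts of $a$ with given source and given target, respectively.

\begin{prop}\label{prop:theoremB}
If all the spaces $L(W,a)$ and $R(a,W')$ are $\bF$-acyclic, then $B\cX_H\to\hofib_H(Bf)$ is an isomorphism on $\bF_p$-homology, for all $H$ and $p$.
\end{prop}

\begin{proof}
Consider the inclusion $\iota:\cX_{H'}\to f\comma H'$. The comma category $(W,a)\comma\iota$ has classifying space $L(W,a)$, so $B\iota$ is an $\bF$-equivalence by Lemma \ref{lem:theoremA}.

For $a:H\to H'$, let $Z$ be the homotopy colimit of $\cX(W,W')_a$ over $\cX_H^{\op}\times\cX_{H'}$. Taking the colimit one variable at a time shows that both projections $B\cX_H\leftarrow Z\to B\cX_{H'}$ are $\bF$-equivalences. The composites
\[
Z\to B\cX_H\to B(f\comma H)\xrightarrow{a_*}B(f\comma H')
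\quad\text{and}\quad
Z\to B\cX_{H'}\to B(f\comma H')
\]
are homotopic, since they factor through the source and target maps of the twisted arrow category of $f\comma H'$. Hence every $a_*$ is an isomorphism on $\bF_p$-homology. By the homological form of Quillen's Theorem B (\cite{MS}, \cite[\S IV.5]{GJ}), so is $B(f\comma H)\to\hofib_H(Bf)$.
\end{proof}

\subsection{Cobordism categories}

Let $B$ be $2$-connected. Orient $\theta^*\gamma$, and fix a $\theta$-structure on $D^{2n}$ whose underlying map to $B$ is constant. Let $\cC$ be the category whose objects are the compact simply connected $2n$-manifolds $W$ with boundary $S^{2n-1}$, with a $\theta$-structure on $TW\oplus\bR$ that matches the fixed one along the boundary. Its morphisms are the simply connected $\theta$-cobordisms which are products on the boundary.

\begin{thm}[Galatius--Madsen--Tillmann--Weiss, Galatius--Randal-Williams]\label{thm:GRW}
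The Pontrjagin--Thom map $B\cC\to\Omega^{\infty-1}\MT\theta$ is a weak equivalence.
\end{thm}

\begin{proof}[References]
Gluing in the disc identifies $\cC$ with the category $\cC^{1,1}_{\theta,L}$ of \cite{GRW}, for $L=D^{2n}$. The equivalence $B\cC_{\theta,L}\simeq\Omega^{\infty-1}\MT\theta$ is in \cite[\S 2]{GRW} and rests on \cite{GMTW}. Now apply \cite[Theorem 3.1]{GRW} for $\kappa=0,1$ and \cite[Theorem 4.1]{GRW} for $l=0,1$. Their numerical hypotheses hold since $d\geq 11$, and $L\to B$ is $2$-connected.
\end{proof}

For $W\in\cC$, we write $\cE(W)$ for either $W\comma\cC$ or $(\cC\comma W)^{\op}$. The two cases behave alike, and the context will show which is meant. An object is a cobordism $N$ with one end $W$. We call its other end $\partial'N$.

By isotopy extension, the space of morphisms from $M$ to $N$ in $\cE(W)$ is the space $\Emb(M,N)$ of \emph{$\theta$-embeddings relative to $W$}. A point of it is an embedding $M\to N$ which is the identity near $W$ and misses $\partial'N$, together with a homotopy relative to $W$ between the two $\theta$-structures on $M$. The side boundary $S^{2n-1}\times[0,1]$ can be pushed into a collar of $W$, and we suppress it. The complement of such an embedding is simply connected by van Kampen's theorem, so it is indeed a morphism of $\cC$.

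\begin{lem}\label{lem:handles}
Let $2\leq k\leq n$. Suppose that $W\in\cC$ is rationally $(k-1)$-connected and that $\pi_k(B)\otimes\bQ=0$. Let $x_1,\dots,x_r\in H_k(W)$, and if $k=n$ suppose that they span a totally isotropic subspace. Then there is an $X\in\cE(W)$ obtained from a collar by attaching $(k+1)$-handles along $r$ disjoint spheres which represent nonzero multiples of the $x_i$.
\end{lem}

\begin{proof}
After passing to multiples, the $x_i$ lift to $\pi_{k+1}(B,W)$. Such a lift determines a regular homotopy class of immersions $S^k\times D^{2n-k}\to W$, and if the class contains an embedding then the $\theta$-structure extends over the trace of the surgery (\cite[Theorem 1.1]{Wall}, \cite[\S 2]{Kreck}). The argument also works for unstable structures, because $\pi_k(S^{2n})=0$.

For $k<n$, general position gives disjoint embeddings. For $k=n$, all intersection numbers vanish. The self-intersection numbers then vanish if $n$ is even, and vanish after doubling the classes if $n$ is odd \cite[Theorem 5.2]{Wall}. The Whitney trick finishes the proof.
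\end{proof}

\section{Spaces of embedded solenoids}\label{sec:solenoids}

In \S\S\ref{sec:solenoids}--\ref{sec:fibration}, we assume that $B$ is $2$-connected and that $\pi_i(B)\otimes\bQ=0$ for $i\leq n+2$.

\subsection{Cabling}

\begin{construction}\label{con:solenoid}
Let $X_0\in\cE(W)$ be obtained from a collar by attaching $r$ handles of index $k$, where $2\leq k\leq n+1$. We define $X_0\supset X_1\supset\cdots$ inductively.

Extend each handle of $X_j$ through the collar. Inside it, take $j+2$ parallel copies of the core, and join them by bands along arcs in $W$, respecting orientations. The result is a neatly embedded $k$-disc. Let $X_{j+1}$ be a regular neighbourhood of the union of $W$ and these $r$ discs, with the restricted $\theta$-structure.

Then $X_{j+1}$ again has $r$ handles of index $k$, and its inclusion into $X_j$ induces multiplication by $j+2$ on $H_k(-,W;\bZ)\cong\bZ^r$. Seen from its other end, $X_j$ has handles of index $d-k\geq 3$, so $\partial'X_j$ is simply connected and $X_j\in\cE(W)$. We call $X_\bullet$ the \emph{solenoid} of $X_0$. The vector space $V:=H_k(X_j,W)$ does not depend on $j$.
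\end{construction}

For $N\in\cE(W)$, put
\[
\Phi(N):=\hocolim_j\Emb(X_j,N),\qquad P(N):=\colim_j\pi_0\map_W(X_j,N),
\]
where $\map_W$ denotes maps extending the inclusion of $W$. For every abelian group $A$,
\begin{equation}\label{eqn:telescope}
\colim_jH^k(X_j,W;A)=\Hom(V,A\otimes\bQ).
\end{equation}
Obstruction theory therefore shows that $P(N)$ is nonempty if and only if the attaching maps of $X_0$ have finite order in $\pi_{k-1}(N)$. In that case it is a torsor under $\Hom(V,\pi_k(N)\otimes\bQ)$, naturally in $N$.

\begin{prop}\label{prop:solenoid}
Let $N\in\cE(W)$. If $k=n+1$, assume that $N$ is rationally $(n-1)$-connected. Let $G$ be the vector space of $(-1)^{n+1}$-symmetric bilinear forms on $V$ if $k=n$, and let $G=0$ otherwise.
\begin{enumerate}
\item Every path component of $\Phi(N)$ is $\bF$-acyclic.
\item The group $G$ acts on $\pi_0\Phi(N)$, naturally in $N$. The stabilisers are linear subspaces, and the forgetful map induces a bijection $\pi_0\Phi(N)/G\cong P(N)$.
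\item If $k=n$ and $\pi_{n+1}(N)\otimes\bQ=0$, then the action is free.
\end{enumerate}
\end{prop}

\subsection{Using embedding calculus}

The proof of Proposition \ref{prop:solenoid} uses the following facts.

\begin{thm}[Weiss, Goodwillie--Weiss, Goodwillie--Klein]\label{thm:calculus}
There is a tower of spaces $T_m(X_j)$, $m\geq 1$, under $\Emb(X_j,N)$. It is natural for restriction in $j$ and for embeddings of $N$, and has the following properties.
\begin{enumerate}
\item The map $\Emb(X_j,N)\to T_m(X_j)$ is $(m(d-2-k)-k+1)$-connected.
\item $T_1(X_j)$ is the space of lifts, relative to $W$, of $X_j\to B$ along $N\to B$.
\item For $m\geq 2$, each homotopy fibre of $T_m(X_j)\to T_{m-1}(X_j)$ is a space of sections of a fibration over the space of unordered $m$-point configurations in $X_j$. The sections are prescribed near the fat diagonal and near the configurations meeting $W$. The fibre $Z_m$ of this fibration is the total homotopy fibre of the cube of spaces of embeddings $S\hookrightarrow N$, for $S\subset\{1,\dots,m\}$. It is $(m-1)(d-2)$-connected.
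\end{enumerate}
\end{thm}

\begin{proof}[References]
The tower and its layers are described in \cite[\S\S 8--10]{Weiss}. For fibres over arbitrary points, see also the proof of \cite[Corollary 3.2]{GW}. The connectivities are \cite[Theorem 1.1 and Fact 5.1]{GW}, which rest on \cite{GK} and apply because $k\leq d-3$. Without $\theta$-structures, the first stage is the space of bundle maps $TX_j\to TN$. The $\theta$-structures are added by pulling back from that stage. This gives (2) and leaves the higher layers unchanged.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:solenoid}]
Put $T_m:=\hocolim_jT_m(X_j)$. Homotopy groups and homotopy fibres commute with sequential homotopy colimits. In particular, the connectivity of $\Phi(N)\to T_m$ tends to infinity with $m$.

\emph{Step 1: the first stage.} The space $\hocolim_j\map_W(X_j,B)$ is simply connected, by \eqref{eqn:telescope} and because $\pi_k(B)$ and $\pi_{k+1}(B)$ are torsion. Hence $\pi_0T_1=P(N)$. Let $F$ be the homotopy fibre of $N\to B$, which is simply connected. At any basepoint and for $i\geq 1$, we have
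\begin{equation}\label{eqn:firststage}
\pi_i(T_1)=\colim_jH^k(X_j,W;\pi_{k+i}F)=\Hom(V,\pi_{k+i}(F)\otimes\bQ).
\end{equation}

\emph{Step 2: the obstruction groups are rational.} Let $m\geq 2$ and fix a point of $T_{m-1}$. It comes from some $T_{m-1}(X_j)$, and we discard the smaller values of $j$. The ordered configuration spaces of $X_j$ are simply connected, so the local system $\pi_t(Z_m)$ is given by a $\Sigma_m$-module. Put $Y_j:=X_j/W\simeq\bigvee^rS^k$, and let $\Delta\subset Y_j^{\wedge m}$ be the fat diagonal. By excision, the cohomology groups which govern the section spaces of Theorem \ref{thm:calculus}(3) are reduced Borel cohomology groups. In the colimit they become
\[
E_m^{s,t}:=\colim_j\tilde H^s_{\Sigma_m}\bigl(Y_j^{\wedge m}/\Delta;\pi_t(Z_m)\bigr).
\]

For an abelian group $A$ and $i\geq 1$, restriction acts on $\tilde H^*(Y_j^{\wedge i};A)$ as multiplication by $(j+2)^i$. So the colimit over $j$ is $\tilde H^*(Y_0^{\wedge i};A\otimes\bQ)$. The space $\Delta$ is a union of partial diagonals, all of whose intersections are smash powers $Y_j^{\wedge i}$ with $i\geq 1$. By Mayer--Vietoris, the same conclusion holds for $Y_j^{\wedge m}/\Delta$. The spectral sequence of the Borel construction now gives
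\begin{equation}\label{eqn:groups}
E_m^{s,t}=\tilde H^s\bigl(Y_0^{\wedge m}/\Delta;\pi_t(Z_m)\otimes\bQ\bigr)^{\Sigma_m}.
\end{equation}
This is a $\bQ$-vector space. Mayer--Vietoris also lets us replace $Y_0$ by $\bigvee^rS^k$ in \eqref{eqn:groups}. So $E_m^{s,t}=0$ for $s>mk$, and $E_2^{s,t}=0$ unless $s\in\{k+1,2k\}$.

\emph{Step 3: vanishing.} We claim that
\begin{equation}\label{eqn:vanishing}
E_m^{t+1,t}=0=E_m^{t,t},\quad\text{except that }E_2^{2n,2n}=G\text{ if }k=n.
\end{equation}
If $m\geq 3$ and $E_m^{s,t}\neq 0$, then
\[
t-s\geq(m-1)(2n-1)+1-m(n+1)=m(n-2)-2n+2\geq n-4\geq 1.
\]
This is the step which needs $n\geq 5$.

Let $m=2$. Then $Z_2$ is the homotopy fibre of $N\setminus\{x\}\to N$, and excision gives $\tilde H_i(Z_2;\bZ)\cong H_{i-2n}(\Omega N;\bZ)$. Thus $Z_2$ is $(2n-1)$-connected with $\pi_{2n}(Z_2)=\bZ$. For $k<n$ we have $s\leq 2k<t$, and the claim follows.

For $k=n$, only $s=t=2n$ remains. The orientation of $N$ picks a generator of $\pi_{2n}(Z_2)$, namely the normal sphere of the diagonal in $N\times N$. Interchanging the two points acts on it by $(-1)^d=-1$. On $\tilde H^{2n}(Y_0^{\wedge 2}/\Delta)=V^\vee\otimes V^\vee$, it acts by $(-1)^n$ times the flip. Hence $E_2^{2n,2n}=G$.

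For $k=n+1$, only $s=2n+2$ and $t\in\{2n+1,2n+2\}$ remain. As $N$ is rationally $(n-1)$-connected, $S^{2n}\to Z_2$ is rationally $(3n-2)$-connected. So $\pi_t(Z_2)\otimes\bQ=0$ for these $t$. This proves \eqref{eqn:vanishing}.

\emph{Step 4: the layers.} Let $\Gamma$ be a homotopy fibre of $T_m\to T_{m-1}$. The fibrewise Postnikov truncations of $Z_m$ give a tower of spaces $\Gamma^{(t)}$ under $\Gamma$. The connectivity of $\Gamma\to\Gamma^{(t)}$ tends to infinity, since the configuration spaces all have dimension $md$. A homotopy fibre of $\Gamma^{(t)}\to\Gamma^{(t-1)}$ is nonempty if an obstruction in $E_m^{t+1,t}$ vanishes. Its components then form a torsor under $E_m^{t,t}$, and its $i$th homotopy group is $E_m^{t-i,t}$.

By \eqref{eqn:groups} and \eqref{eqn:vanishing}, $\Gamma$ is therefore $\bF$-acyclic unless $m=2$ and $k=n$. In that case its components are $\bF$-acyclic, and the primary difference of sections makes $\pi_0\Gamma$ a torsor under $G$. This torsor structure is canonical, because the orientation of $N$ fixes the coefficient system. It is preserved by embeddings $N\to N'$, as these preserve orientations.

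\emph{Step 5: conclusion.} The sets $\pi_0\Gamma$ for $m=2$ form a principal $G$-covering $\tilde T\to T_1$, natural in $N$, and by Step 4 the map $\Phi(N)\to\tilde T$ is an $\bF$-equivalence. Over each component of $T_1$, the monodromy is a homomorphism $\pi_1(T_1)\to G$. By \eqref{eqn:firststage} it is a map of $\bQ$-vector spaces, so its kernel and image are linear subspaces.

All homotopy groups of the components of $\tilde T$ are thus $\bQ$-vector spaces, which gives (1). The action on $\pi_0\Phi(N)=\pi_0\tilde T$ has orbit set $\pi_0T_1=P(N)$, and its stabilisers are the images of the monodromy. This gives (2). Under the hypothesis of (3), $\pi_{n+1}(F)\otimes\bQ=0$, so $\pi_1(T_1)=0$.
\end{proof}

\begin{cor}\label{cor:solenoid}
Let $\cL\subset\cE(W)$ be a subcategory which contains the tower $X_\bullet$. If $k=n+1$, assume that its objects are rationally $(n-1)$-connected. Suppose that
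\[
\Phi_\cL(N):=\hocolim_j\cL(X_j,N)\subset\Phi(N)
\]
is the preimage of a subset $P_\cL(N)\subset P(N)$, for each $N\in\cL$. Then $\hocolim_\cL\pi_0\Phi_\cL$ and $\hocolim_\cL P_\cL$ are $\bF$-acyclic.
\end{cor}

\begin{proof}
The space $\hocolim_\cL\Phi_\cL=\hocolim_jB(X_j\comma\cL)$ is contractible. Apply Proposition \ref{prop:solenoid}(1), and then Proposition \ref{prop:solenoid}(2) with Lemma \ref{lem:quotient}.
\end{proof}

\section{Surgery up to the middle dimension}\label{sec:surgery}

For $1\leq k\leq n-1$, let $\cC^k\subset\cC$ consist of the objects and morphisms which are rationally $k$-connected. For $2\leq k\leq n$, let $\cS^k\subset\cC^{k-1}$ have the same objects as $\cC^{k-1}$, and those morphisms $M:W\to W'$ with $H_k(M,W')=0$. We obtain a chain of subcategories
\[
\cD=\cS^n\subset\cC^{n-1}\subset\cS^{n-1}\subset\cdots\subset\cC^2\subset\cS^2\subset\cC^1=\cC,
\]
in which $\cC^k$ is full in $\cS^k$. The equality $\cD=\cS^n$ follows from Poincar\'e duality, $H_i(M,W')\cong H^{d-i}(M,W)$. In view of Theorem \ref{thm:GRW}, the next two propositions prove Theorem \ref{main:B}(1).

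We shall use the following consequence of Mayer--Vietoris. If $M\subset N$ in $\cE(W)$, and both $\partial'M$ and $N$ are rationally $l$-connected, then so is the complement of $M$ in $N$.

\subsection{Surgery on morphisms}

\begin{prop}
For $2\leq k\leq n$, the map $B\cS^k\to B\cC^{k-1}$ is an $\bF$-equivalence.
\end{prop}

\begin{proof}
Let $W\in\cC^{k-1}$ and let $\cL:=(\cS^k\comma W)^{\op}\subset\cE(W)$, where the comma category is formed in $\cC^{k-1}$. By Lemma \ref{lem:theoremA}, we must show that $B\cL$ is $\bF$-acyclic.

The objects of $\cL$ are the $N$ for which $N$ and $\partial'N$ are rationally $(k-1)$-connected. An embedding $M\to N$ lies in $\cL$ if and only if $H_k(N,M)=0$. Since $H_{k-1}(M,W)=0$, this says that $H_k(M,W)\to H_k(N,W)$ is onto. So $h(N):=H_k(N,W)$ defines a functor from $\cL$ to the category $\cV$ of finite-dimensional $\bQ$-vector spaces and surjections. As $\cV$ has a terminal object, it suffices to show that $B(V\comma h)$ is $\bF$-acyclic for $V=\bQ^r$. This space is the homotopy colimit of the functor $S$ which sends $N$ to the set of surjections $V\to H_k(N,W)$.

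Let $X_0$ be the boundary connected sum of a collar of $W$ with $r$ copies of $S^k\times D^{d-k}$. It embeds in a larger collar, and so has a $\theta$-structure. Each $X_j$ is rationally $(k-1)$-connected. So is $\partial'X_j$, because $d-k\geq k+1$. Hence the solenoid lies in $\cL$.

The set $P(N)$ is a torsor under $\Hom(V,H_k(N))$, and maps equivariantly to $\Hom(V,H_k(N,W))$. Corollary \ref{cor:solenoid} applies, with $P_\cL(N)$ the preimage of $S(N)$. The sequence
\[
H_k(W)\to H_k(N)\to H_k(N,W)\to 0
\]
is exact. So $S$ is the quotient of $P_\cL$ by the natural action of $\Hom(V,H_k(W))$, whose stabilisers are linear subspaces. Lemma \ref{lem:quotient} finishes the proof.
\end{proof}

\subsection{Surgery on objects}

\begin{prop}
For $2\leq k\leq n-1$, the map $B\cC^k\to B\cS^k$ is an $\bF$-equivalence.
\end{prop}

\begin{proof}
Let $W\in\cS^k$ and let $\cL:=W\comma\cC^k$, formed in $\cS^k$. This is the full subcategory of $\cE(W)$ on those $N$ for which $N$ and $\partial'N$ are rationally $k$-connected. We show that $B\cL$ is $\bF$-acyclic.

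Apply Lemma \ref{lem:handles} to a basis of $H_k(W)$. This gives an $X_0$ with handles of index $k+1\leq n$. Let $P$ be the functor associated with its solenoid. For $N\in\cL$, the group $\pi_k(N)$ is finite, so $P(N)$ is nonempty. The \v{C}ech nerve $[q]\mapsto P(N)^{q+1}$ therefore has contractible realisation, and
\[
B\cL\simeq\bigl|\,[q]\mapsto\hocolim_\cL P^{q+1}\,\bigr|.
\]
It suffices to show that each $\hocolim_\cL P^{q+1}$ is $\bF$-acyclic.

Replace every handle of $X_0$ by $q+1$ thin parallel copies, and cable each copy in the same way as the original. We obtain a solenoid $X^{(q)}_\bullet$. As a tower of spaces under $W$, it is homotopy equivalent to the union along $W$ of $q+1$ copies of $X_\bullet$. So its functor of homotopy classes is $P^{q+1}$. Each $X^{(q)}_j$ is rationally $k$-connected. So is $\partial'X^{(q)}_j$, because $d-k-1\geq k+2$. Thus $X^{(q)}_\bullet$ lies in $\cL$, and Corollary \ref{cor:solenoid} applies.
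\end{proof}

\section{The fibration over the hermitian \texorpdfstring{$Q$}{Q}-construction}\label{sec:fibration}

\subsection{The intersection form as a functor}

For $W\in\cD$, let $f(W)$ be $H_n(W)$ with its intersection form. For a morphism $M:W\to W'$, we have $H_{n+1}(M)=0$ and exact sequences
\begin{gather*}
0\to H_n(W)\to H_n(M)\to H_n(M,W)\to 0,\\
0\to H_{n+1}(M,W')\to H_n(W')\to H_n(M)\to 0.
\end{gather*}
Let $U$ be the kernel of $H_n(W')\to H_n(M)$, and let $U'\subset H_n(W')$ be the preimage of $H_n(W)\subset H_n(M)$. Classes in $\partial M$ which bound in $M$ have zero intersection number. Hence the surjection $U'\to H_n(W)$, whose kernel is $U$, preserves the forms, and $U'\subset U^\perp$. Since $\dim U=\dim H_n(M,W)$ by duality, counting dimensions gives $U'=U^\perp$.

We have thus obtained a morphism $f(M):f(W)\to f(W')$ of $\cW$. As a linear relation, it consists of the pairs of classes which agree in $H_n(M)$. By Mayer--Vietoris, $f$ is a functor. A morphism $f(M)$ is invertible exactly if $M$ is a rational homology cobordism.

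Theorem \ref{main:B}(2) follows from Proposition \ref{prop:theoremB} and the next two propositions. We fix a morphism $a:H\to H'$ of $\cW$, given by $U\subset H'$ and $U^\perp/U\cong H$, and put $r:=\dim U$.

\subsection{Lifts with given target}

\begin{prop}
For $W'\in\cD_{H'}$, the space $R(a,W')$ is $\bF$-acyclic.
\end{prop}

\begin{proof}
Let $\cL\subset\cE(W')$ be the full subcategory on the morphisms $N:\partial'N\to W'$ of $\cD$ for which $H_n(W')\to H_n(N)$ has kernel $U$. For such an $N$, there is a unique isometry $H_n(\partial'N)\cong H$ which makes $N$ a lift of $a$. Every embedding in $\cL$ induces the identity of $H_{n+1}(-,W')=U$, so its complement is a rational homology cobordism. Hence $R(a,W')\simeq B\cL$.

Apply Lemma \ref{lem:handles} to a basis of $U$, to get an $X_0$ with $(n+1)$-handles. The map
\[
H_n(W')\to H_n(X_j)\to H_n(X_j,\partial'X_j)\cong\bQ^r
\]
records the intersection numbers with the attaching spheres. It is onto, since the form is nondegenerate. So $\partial'X_j$ is rationally $(n-1)$-connected, and the solenoid lies in $\cL$.

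For $N\in\cL$, the attaching maps have finite order in $\pi_n(N)$, and $\pi_{n+1}(N)\otimes\bQ=H_{n+1}(N)=0$. Hence $P(N)$ is a single point. By Corollary \ref{cor:solenoid}, $B\cL=\hocolim_\cL P$ is $\bF$-acyclic.
\end{proof}

\subsection{Lifts with given source}

Here the linking numbers of Proposition \ref{prop:solenoid} meet the intersection form.

\begin{prop}
For $W\in\cD_H$, the space $L(W,a)$ is $\bF$-acyclic.
\end{prop}

\begin{proof}
Let $\cL\subset\cE(W)$ have as objects the morphisms $N:W\to\partial'N$ of $\cD$ with $\dim H_n(N,W)=r$, and as morphisms the embeddings which are rational homology isomorphisms. Let $I(N)$ be the set of isometries $H'\cong H_n(\partial'N)$ which make $N$ a lift of $a$. Then
\[
L(W,a)\simeq\hocolim_\cL I.
\]

Let $X_0$ be the boundary connected sum of a collar of $W$ with $K:=\natural^r(S^n\times D^{n+1})$. Its solenoid lies in $\cL$. The form $H'$ is the orthogonal sum of $H$ and a hyperbolic form with Lagrangian $U$, so $I(X_0)$ is nonempty. We fix an element of it, which identifies $H_n(X_0)$ with $H'/U$ and $V$ with $H'/U^\perp$.

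Comparing torsors under $\Hom(V,H_n(N))$ shows that $P(N)$ is the set of linear maps $H'/U\to H_n(N)$ under $H$. Corollary \ref{cor:solenoid} applies, with $P_\cL(N)$ the subset of isomorphisms. The complement of an embedding in $\cL$ is a rational homology cobordism, and so induces an isometry between its two ends. This factors the forgetful map naturally as
\begin{equation}\label{eqn:covers}
\pi_0\Phi_\cL(N)\longrightarrow I(N)\longrightarrow P_\cL(N).
\end{equation}
We show that the first map is a bijection. The proposition then follows from Corollary \ref{cor:solenoid}.

We have $\pi_{n+1}(N)\otimes\bQ=H_{n+1}(N)=0$. By Proposition \ref{prop:solenoid}, the fibres of the composite \eqref{eqn:covers} are therefore $G$-torsors. The fibres of the second map are torsors under the group $G'$ of isometries of $H'$ which preserve $U$ and induce the identity on $H'/U$. Such an isometry has the form $1+\varphi$, with $\varphi:H'\to U$ and
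\[
\langle\varphi x,y\rangle+\langle x,\varphi y\rangle=0\quad\text{for all }x,y\in H'.
\]
This equation forces $\varphi(U^\perp)=0$. So $\varphi\mapsto\langle\varphi-,-\rangle$ identifies $G'$ with the vector space of $(-1)^{n+1}$-symmetric forms on $V$. In particular $\dim G'=\dim G$.

Taking homotopy colimits in \eqref{eqn:covers} gives a map from a principal $G$-covering of $\hocolim_\cL P_\cL$ to a principal $G'$-covering. The first covering is connected, by Corollary \ref{cor:solenoid}. The monodromy of the second therefore factors through that of the first, and the map is equivariant for a homomorphism $\rho:G\to G'$. Any such homomorphism is $\bQ$-linear. So it remains to show that the image of $\rho$ spans $G'$. That image contains the isometry induced by any $\theta$-embedding $X_0\to X_0$ which is homotopic to the identity relative to $W$.

Regard $K\subset S^{2n+1}$ as a neighbourhood of a trivial framed link. Let $\lambda_i,\mu_i\in H_n(\partial K)$ be its longitudes and meridians, so that the $\mu_i$ span $U$. Let $e:K\to K$ be an orientation-preserving embedding homotopic to the identity, and let $(\ell_{ij})$ be the linking matrix of the image of the framed link. The $n$th homology of $K\setminus e(K)$ is detected by linking numbers with the cores of $e(K)$ and of $S^{2n+1}\setminus K$. Computing these, with the meridians suitably oriented, gives
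\[
e(\mu_i)=\mu_i,\qquad e(\lambda_i)=\lambda_i+\sum\nolimits_j\ell_{ij}\mu_j.
\]
So the corresponding element of $G'$ is the linking matrix, up to an overall sign.

Now shrink $X_0$ into itself, and then move the $u$th core once through the $v$th, where $u=v$ is allowed. This is a regular homotopy relative to $W$ which ends at an embedding, and it makes that embedding a $\theta$-embedding. The linking matrix is $\pm(E_{uv}+(-1)^{n+1}E_{vu})$, where the $E_{uv}$ are the matrix units. These matrices span $G'$, so $\rho$ is an isomorphism.
\end{proof}

This completes the proof of Theorem \ref{main:B}.

\section{The endgame: the Madsen--Tillmann space and its characteristic classes}\label{sec:endgame}

\subsection{Changing the tangential structure}

\begin{lem}\label{lem:change}
Let $K$ be a product of rational Eilenberg--Mac Lane spaces in degrees between $4$ and $n+2$. Let $B'$ be the homotopy fibre of a map $B\to K$, and let $\theta':B'\to BO(d)$ be the induced structure. Then $B\cH_{\theta'}\to B\cH_\theta$ is a weak equivalence.
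\end{lem}

\begin{proof}
For an object or a morphism $M$ of $\cH_\theta$, the cohomology $H^*(M,\partial M;\bQ)$ is concentrated in degree $\dim M>n+2$. So the space of lifts of its $\theta$-structure to a $\theta'$-structure, relative to the boundary, is contractible. Hence the nerves are levelwise equivalent.
\end{proof}

Let $\theta$ be as in Theorem \ref{main:A}. We apply Lemma \ref{lem:change} with $K$ the rationalisation of the Postnikov truncation $\tau_{\leq n+2}B$, whose homotopy groups lie in degrees $n+1$ and $n+2$. Then $\theta'$ satisfies the hypotheses of Theorem \ref{main:B}.

\begin{lem}\label{lem:MTchange}
The map $\Omega^{\infty-1}\MT\theta'\to\Omega^{\infty-1}\MT\theta$ is an $\bF$-equivalence.
\end{lem}

\begin{proof}
The map $B'\to B$ has $\bF$-acyclic fibre $\Omega K$. So the cofibre $C$ of $\MT\theta'\to\MT\theta$ is a rational spectrum, with $\pi_i(C)=H_{d+i}(B,B')$. The reduced homology of $K$ lies in degrees $n+1$, $n+2$ and $\geq 2n+2$, and that of $B'$ lies in degrees $\geq n+3$. By the Serre spectral sequence, $H_{2n}(B,B')=H_{2n+1}(B,B')=0$. Thus $\pi_{-1}(C)=\pi_0(C)=0$, and every homotopy fibre is a connected space with rational homotopy groups.
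\end{proof}

\subsection{Completion}\label{subsec:completion}

\begin{proof}[Proof of Theorem \ref{main:A}]
By Theorem \ref{main:B}(1) and Lemma \ref{lem:MTchange}, the map
\[
\beta:B\cD_{\theta'}\to\Omega^{\infty-1}\MT\theta
\]
is an $\bF$-equivalence. Let $\eta:B\cW\to B\cW^\wedge$ be the completion map. The $p$-completion of a nilpotent space is local for $\bF_p$-homology \cite[Chapter VI]{BK}. So $B\cW^\wedge$ is local for $\beta$, and there is a map $\sigma$, unique up to a contractible choice, with a homotopy $\sigma\circ\beta\simeq\eta\circ Bf$.

Taking homotopy fibres over the zero form, we obtain a lift of $\alpha$:
\[
B\cH_\theta\simeq B\cH_{\theta'}\longrightarrow\hofib(Bf)\longrightarrow\hofib(\eta\circ Bf)\longrightarrow\hofib(\sigma).
\]
The first arrow is an isomorphism on $\bF_p$-homology, by Theorem \ref{main:B}(2). The third is a base change of $\beta$, hence an $\bF$-equivalence.

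For the second arrow, we use that $\pi_1(B\cW)$ is finite. Indeed, the hyperbolic map is injective on $K_0$, so $\pi_1(B\cW)$ is the cokernel of $K_1(\bQ)\to GW_1^{(-1)^n}(\bQ)$. For odd $n$ the target is zero. For even $n$ it is $\bZ/2\times\bQ^\times/(\bQ^\times)^2$, by determinant and spinor norm, and the cokernel is $\bZ/2$.

It follows that $R:=\hofib(\eta)$ is connected. Its homotopy groups are $\bQ$-vector spaces by the arithmetic square, so it is $\bF$-acyclic. The fibre sequence
\[
\hofib(Bf)\to\hofib(\eta\circ Bf)\to R
\]
is pulled back from $Bf$ along $R\to B\cW$. Its monodromy is trivial, because the divisible group $\pi_1(R)$ maps trivially to the finite group $\pi_1(B\cW)$. By the Serre spectral sequence, the second arrow is an isomorphism on $\bF_p$-homology as well. The case of $\bZ/m$-coefficients follows from the Bockstein sequences.
\end{proof}

\subsection{Miller--Morita--Mumford classes}

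\begin{proof}[Proof of Theorem \ref{main:C}]
Here $\theta'=\theta$, and $2n+k$ is a multiple of $4$.

\emph{Rational vanishing.} Let $B\to K:=\prod_iK(\bQ,4i)$ be given by the Pontrjagin classes. Put $\tilde B:=B\times^h_K\Sigma\Omega K$, with induced structure $\tilde\theta$. Decomposable classes vanish on a suspension, so $c$ is rationally zero on $\tilde B$. It suffices to show that $\alpha$ lifts to $\Omega^{\infty-1}\MT\tilde\theta$.

Pick $x\in S^{2n-1}$. For a morphism $M$ of $\cH_\theta$, consider the nullhomotopies of $M\to K$ which are constant on the arc $\{x\}\times[0,1]$. They form a contractible space, since $M$ is rationally acyclic. The same holds for objects. So we may add such nullhomotopies to the data of $\cH_\theta$ without changing its classifying space.

The Pontrjagin--Thom map is defined on the closed-up cobordism $M\cup(D^{2n}\times[0,1])$. On the first piece we have the chosen nullhomotopy of the map to $K$, and on the second the constant one. The space $\Sigma\Omega K$ is the fibrewise join over $K$ of two path fibrations. Interpolating across a fixed collar in $D^{2n}$ therefore lifts the $\theta$-structure to a $\tilde\theta$-structure, compatibly with composition. This gives the required lift of $\alpha$.

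\emph{Infinite order.} Let $\theta_{2n}:B_{2n}\to BO(2n)$ be the restriction of $\theta$. Let $\cM_g$ be the component of the moduli space of $\theta_{2n}$-manifolds which contains $\#^g(S^n\times S^n)$ with a disc removed, with its standard structure. Let $\Gamma_g$ be the isometry group of the integral intersection form of this manifold. Trivial $n$-handles are morphisms of $\cD$, so the inclusions of objects combine to a map $\cM_\infty\to B\cD$ from the stabilised moduli space. This map covers $B\Gamma_\infty\to B\cW$.

By \cite[Theorem 1.8]{GRW}, there is a homology equivalence $\cM_\infty\to\Omega^\infty_0\MT\theta_{2n}$. Maps into nilpotent spaces and their completions extend uniquely along homology equivalences. We thus obtain maps
\[
\Omega^{\infty-1}\MT\theta\xleftarrow{\ u\ }\Omega_0^\infty\MT\theta_{2n}\xrightarrow{\ v\ }B\Gamma_\infty^+
\]
such that $u^*\kappa_c=\kappa_c$ and $\sigma\circ u$ factors through $v$ up to homotopy.

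By Borel \cite{Borel}, $\pi_k(B\Gamma_\infty^+)\otimes\bQ$ is one-dimensional. By the family signature theorem \cite{RW}, a class detecting it pulls back under $v$ to $\kappa_L$, where $L$ is the component of the $L$-class of degree $2n+k$. We have $\pi_k(\MT\theta_{2n})\otimes\bQ=H_{2n+k}(B_{2n})$, and $H^*(B;\bQ)\to H^*(B_{2n};\bQ)$ is injective. As $c$ is not a multiple of $L$, there is a $z\in\pi_k(\MT\theta_{2n})$ with $\kappa_L(z)=0$ and $\kappa_c(z)\neq 0$. After replacing $z$ by a multiple, $v_*z=0$. Then $u_*z$ lifts to a map $S^k\to\hofib(\sigma)$ on which $\kappa_c$ takes a nonzero integer value $b$.

Suppose that $l\cdot\alpha^*\kappa_c=0$ for an integer $l$. By Theorem \ref{main:A}, $l\kappa_c$ vanishes in $H^k(\hofib(\sigma);\bZ/m)$ for every $m$. So every $m$ divides $lb$, and $l=0$.
\end{proof}

The class $\kappa_c$ is nonzero in $H^k(\hofib(\sigma);\bQ)$, by the second part of the proof. Hence Theorem \ref{main:A} is false with rational coefficients.

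\end{document}
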